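\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\high}{\mathrm{high}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\E}{\mathbb{E}}
\newenvironment{algobox}[1]{\begin{quote}\hrule\smallskip\textbf{\textsc{#1}}\par}{\smallskip\hrule\end{quote}}

\title{Parallel Reachability and Shortest Paths\\ without the Transitive Closure Bottleneck}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give randomized parallel algorithms for single-source reachability and exact shortest paths on directed $n$-vertex $m$-edge graphs with $\Ot(m)$ work and $n^{1+o(1)}/\sqrt m$ depth. On dense graphs the depth is $n^{o(1)}$. The best previous depth was $n^{9/10+o(1)}/m^{2/5}$, which is $n^{1/10+o(1)}$ on dense graphs, and our bound was known only under the hypothesis that the matrix multiplication exponent is $2$. We also solve both problems in polylogarithmic depth with $O(n^{2+\mu})$ work, for every constant $\mu>0$. None of our algorithms uses fast matrix multiplication.
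\end{abstract}

\section{Introduction}

Let $G$ be a digraph with $n$ vertices, $m\ge n$ edges and a source $s$. The single-source reachability problem is to find the vertices that $s$ reaches. The single-source shortest paths problem (SSSP) is to find their distances from $s$. Both take near-linear time sequentially. In the parallel setting we measure an algorithm by its \emph{work}, the total number of operations, and its \emph{span} or \emph{depth}, the longest chain of dependent operations. We write $\Ot(\cdot)$ to hide polylogarithmic factors.

Graph search has near-linear work but may have linear span. Repeated squaring has polylogarithmic span, but it computes the whole transitive closure and costs as much as matrix multiplication. The difficulty of getting low span more cheaply is called the \emph{transitive closure bottleneck} \cite{KK90}. In this paper we remove the bottleneck on dense digraphs, and we lower the span of near-linear work algorithms by a polynomial factor whenever $m\ge n^{1+\Omega(1)}$.

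\subsection{Prior Work and Background}

\paragraph{Background on Parallel Reachability.}
A $\beta$-shortcut set is a set of added edges that preserves reachability and joins every reachable pair by a path of at most $\beta$ edges. Once one is known, breadth-first search (BFS) has span $\Ot(\beta)$. A folklore sampling argument going back to \cite{UY91} shows that $\Ot(m)$ added edges suffice for $\beta=n/\sqrt m$, but it does not find them quickly.

Fineman \cite{Fin18} obtained near-linear work with span $\Ot(n^{2/3})$, and Jambulapati, Liu and Sidford \cite{JLS19} lowered the span to $n^{1/2+o(1)}$. Ashvinkumar, Bernstein, Probst Gutenberg and Saranurak \cite{ABPS26} then achieved
\begin{equation}\label{eq:old}
\Ot(m)\text{ work}\qquad\text{and}\qquad (n^{\omega}/m)^{1/(2\omega-2)}\,n^{o(1)}\text{ span},
\end{equation}
where $\omega$ is the matrix multiplication exponent. With the recent bound $\omega\le 9/4$ \cite{OAI26}, this span is $n^{9/10+o(1)}/m^{2/5}$. It meets the folklore bound on non-sparse graphs only if $\omega=2$.

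For polylogarithmic span, Kogan and Parter \cite{KP26} obtained work $\Ot(T^{\omega/2})$, where $T\le n^2$ is the size of the transitive closure. When $T=\Theta(n^2)$, this is still the cost of matrix multiplication.

\paragraph{Background on Parallel Shortest Paths.}
Hopsets are the analogue of shortcut sets for approximate distances. Cao, Fineman and Russell \cite{CFR20} built hopsets with $n^{1/2+o(1)}$ hops in near-linear work, and \cite{RHMGZ23,CF23} obtained exact SSSP with the same span. The span was lowered to $(n^3/m)^{1/4}n^{o(1)}$ in \cite{ABPS26}, where it was asked whether $n^{1+o(1)}/\sqrt m$ hops can be reached in near-linear time assuming $\omega=2$. Hoppenworth, Li, Mahabadi and Tarnawski \cite{HLMT26} answered this by proving \eqref{eq:old} for SSSP.

\subsection{Our Results}

All our algorithms are randomized and succeed with high probability. Edge weights are polynomially bounded non-negative integers. Table~\ref{tab} compares the results with earlier ones.

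\paragraph{Parallel Reachability and SSSP.}
Our main result replaces $\omega$ by $2$ in \eqref{eq:old}, unconditionally.

\begin{theorem}[Near-linear Work]\label{thm:main}
Single-source reachability and exact SSSP on digraphs can be solved with $\Ot(m)$ work and $n^{1+o(1)}/\sqrt m$ span. More generally, for every $x\in[1,n]$ they can be solved with $\Ot(m+nx)$ work and $\sqrt{n/x}\cdot n^{o(1)}$ span.
\end{theorem}

With slightly more than quadratic work, the span becomes polylogarithmic.

\begin{theorem}[Polylogarithmic Span]\label{thm:nc}
For every constant $\mu>0$, single-source reachability can be solved with $O(Tn^{\mu})$ work, and exact SSSP with $O(n^{2+\mu})$ work, both in $(\log n)^{O(1/\mu)}$ span.
\end{theorem}

The exponent $2$ cannot be lowered, since the input may have $\Omega(n^2)$ edges.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
 & Span with $\Ot(m)$ work & Same, $m=\Theta(n^2)$ & Work for polylog span\\
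\hline\hline
Previous, $\omega=3$ & $n^{3/4}/m^{1/4}$ & $n^{1/4}$ & $T^{3/2}\le n^3$\\
Previous, $\omega=9/4$ & $n^{9/10}/m^{2/5}$ & $n^{1/10}$ & $T^{9/8}\le n^{9/4}$\\
This paper & $n/\sqrt m$ & $n^{o(1)}$ & $Tn^{\mu}\le n^{2+\mu}$\\
\hline
\end{tabular}
\caption{Bounds up to $n^{o(1)}$ factors. The last column is for reachability. The previous bounds are from \cite{ABPS26,HLMT26,KP26}.}\label{tab}
\end{table}

\paragraph{Shortcut Sets and Hopsets.}
Both theorems come from new constructions of hopsets, which are in particular shortcut sets.

\begin{theorem}[Hopsets]\label{thm:hop}
Let $1/\mathrm{polylog}(n)\le\eps\le1$.
\begin{enumerate}
\item[(a)] For every integer $1\le J\le\sqrt{\log n}$, a $((\log n)^{O(J)},\eps)$-hopset can be computed with $Tn^{5/J}(\log n)^{O(J)}$ work and $(\log n)^{O(J)}$ span.
\item[(b)] For every $x\in[1,n]$, a $(\sqrt{n/x}\cdot n^{o(1)},\eps)$-hopset of size $\Ot(nx)$ can be computed with $\Ot(m+nx)$ work and $\sqrt{n/x}\cdot n^{o(1)}$ span.
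\end{enumerate}
\end{theorem}

To our knowledge these bounds are new even for sequential algorithms. Our results give no improvement when $m=O(n)$; see Section~\ref{sec:open}.

\paragraph{Related Work on Shortcut Sets and Hopsets.}
Hesse \cite{Hes03} showed that, for every small $\delta>0$, some graphs with $n^{1+\delta}$ edges need $\Omega(n^{2-\delta})$ shortcuts to reach subpolynomial diameter. So nearly quadratic work is necessary for polylogarithmic-hop shortcut sets even on such sparse inputs. Shortcut sets and hopsets with fewer hops than the folklore bound exist \cite{KP22,BW23}, but no near-linear time construction of them is known.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:overview} describes the ideas. Section~\ref{sec:shortcut} contains the main new ingredient, a shortcut set construction for acyclic graphs. Section~\ref{sec:reach} derives Theorem~\ref{thm:hop}(a) and reachability in polylogarithmic span. Section~\ref{sec:hopset} proves Theorem~\ref{thm:hop}(b), and Section~\ref{sec:sssp} completes Theorems~\ref{thm:main} and~\ref{thm:nc}. Section~\ref{sec:open} lists open problems.

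\section{Preliminaries}\label{sec:prelim}

\paragraph{Graphs and Paths.}
We assume that $n$ is sufficiently large, and $\log$ has base $2$. We discard loops and keep only the lightest of any parallel edges. The length of a path $P$ is $w(P)$, and its \emph{hops} are its edges. We write $\dist^{(h)}$ for the least length of a path with at most $h$ hops. To \emph{split} a path is to partition its vertices into consecutive subpaths.

\paragraph{Reachability Relations.}
We write $u\preceq v$ if $u$ reaches $v$, including the case $u=v$. The number of such pairs is $T$, so $T\ge m+n$. The ancestors and descendants of $v$ are $R^-(v)=\{u:u\preceq v\}$ and $R^+(v)=\{u:v\preceq u\}$. The \emph{interval} between $a$ and $b$ is $I(a,b)=R^+(a)\cap R^-(b)$.

A set $W$ is \emph{convex} if $I(a,b)\subseteq W$ for all $a,b\in W$. In that case reachability in $G[W]$ agrees with reachability in $G$. Intervals are convex. A subset of a convex set $W$ is convex if it is closed under taking ancestors in $W$, or under taking descendants in $W$.

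\paragraph{Shortcut Sets and Hopsets.}
A \emph{$\beta$-shortcut set} is a set $H$ of edges $uv$ with $u\preceq v$ such that every pair $u\preceq v$ is joined by a path of at most $\beta$ hops in $G\cup H$. A weighted edge $uv$ is \emph{valid} if its weight is finite and at least $\dist_G(u,v)$. A \emph{$(\beta,\eps)$-hopset} is a set $H$ of valid edges with $\dist^{(\beta)}_{G\cup H}(u,v)\le(1+\eps)\dist_G(u,v)$ for all $u,v$.

\paragraph{Parallel Primitives.}
Sorting takes near-linear work and polylogarithmic span. With positive integer weights, a search up to distance $r$ can settle all vertices at one distance together. It takes $\Ot(r)$ span, and work near-linear in the number of vertices and edges scanned.

\paragraph{Probability.}
We bound work and output size in expectation. Given such a bound, one obtains a worst-case bound by running $O(\log n)$ independent copies and aborting those that exceed it by a large constant factor. (The bounds involving $T$ are in expectation if $T$ is not given.) We use the Chernoff bound $\Pr[X\ge t]\le 2^{-t}$ for $t\ge 6\E[X]$, where $X$ is a sum of independent $\{0,1\}$ variables.

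\section{High-Level Overview}\label{sec:overview}

We describe the ideas for reachability in a directed acyclic graph (DAG).

\subsection{Summary of Prior Work}
The algorithms of \cite{Fin18,JLS19} sample \emph{pivots}. Each pivot adds a \emph{star} of shortcuts from its ancestors and to its descendants. If a pivot lies in the interval between the endpoints of a path, it is a \emph{bridge}, and its star shortens the path to two hops. The algorithm then partitions the vertices by their relations to the pivots and recurses.

It is shown in \cite{ABPS26} that a path is cut into about $\sqrt{n/x}$ pieces before its pieces have at most $x$ ancestors and descendants in their subproblems. That algorithm finishes by computing about $n/x$ transitive closures, each on about $x$ vertices. This last step is the only source of $\omega$. It would be enough to shortcut an $x$-vertex DAG to $x^{o(1)}$ hops with $x^{2+o(1)}$ work.

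\subsection{Summary of Our Main Result}
A quadratic budget allows subproblems to overlap: we can afford about $(n/K)^2$ subproblems of size $K$. We use this freedom to shrink subproblems by a large factor $k$ while cutting each path only polylogarithmically often. Two ideas are involved.

\paragraph{Two Pivots Separate a Path from Its Ancestors.}
Sample about $k$ pivots and suppose that none is a bridge of the path $P$. We show that $P$ splits into $O(\log^2n)$ windows with the following property. For each window there are pivots $c,d$ such that the window lies in $R^+(c)\setminus R^-(d)$ and has no pivot ancestor in that set. The window then has few ancestors there. Trying all pairs $(c,d)$ gives about $k^2$ subproblems, in each of which ancestor sets are $k$ times smaller.

\paragraph{Intervals Let Us Merge Subproblems.}
Recursing in this way would create too many subproblems. However, our subproblems are convex, so an interval inside one of them is an interval of the whole graph. Suppose ancestor sets have size at most $K$, and sample a global set of about $kn/K$ pivots. A path splits into a prefix with no pivot ancestor, a suffix with no pivot descendant, and a middle. The prefix and the suffix have already made progress. The middle lies in an interval $I(a,b)$ between two pivots, of size at most $K$.

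There are only about $(kn/K)^2$ such intervals, \emph{however many subproblems produce them}. We process each once. Thus every level costs $n^2k^{O(1)}$, and the overhead does not compound. With $k=n^{1/J}$ there are $J$ levels, and every path is shortened to $(\log n)^{O(J)}$ hops.

\paragraph{What Is Borrowed.}
Pivots, stars and bridges are from \cite{Fin18,JLS19}. Separating a prefix and a suffix according to sampled ancestors and descendants appears in related forms in \cite{ABPS26,KP26}. The two ideas above are, as far as we know, new. Section~\ref{sec:reach} uses the rounding of \cite{KS97}, layered graphs as in \cite{KP26}, and repeated hop reduction as in \cite{HJS26,KP26}. Section~\ref{sec:hopset} is a variant of the decomposition of \cite{CFR20}, stopped early as in \cite{ABPS26,HLMT26} and analyzed with the tournament argument of \cite{JLS19}. We prove it in full because we need it in a particular form.

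\section{Shortcut Set Construction}\label{sec:shortcut}

Define $B(n,J)=3\bigl(2+(1+\log n)^2\bigr)^J$. This section proves the following.

\begin{theorem}\label{thm:dag}
Let $G$ be an $n$-vertex DAG in which no path has more than $h\ge1$ hops, and let $1\le J\le\log n$ be an integer. There is an algorithm that always outputs a $B(n,J)$-shortcut set of $G$, using $\Ot(Tn^{5/J})$ expected work and $\Ot(h)$ span.
\end{theorem}

\subsection{The Algorithm}
Let $k=n^{1/J}$ and $p_j=k^j/n$. For $j=1,\dots,J$, the pivot set $S_j$ contains each vertex with probability $p_j$, all independently. In particular $S_J=V$. At level $j$, for a convex set $W$, define
\begin{align*}
\low(W)&=\{v\in W: R^-(v)\cap W\cap S_j=\emptyset\},\\
\high(W)&=\{v\in W\setminus\low(W): R^+(v)\cap W\cap S_j=\emptyset\}.
\end{align*}
The first set is closed under ancestors in $W$ and the second under descendants in $W$. Hence both are convex.

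\begin{algobox}{Interval Shortcutting}
Start with $H=\emptyset$ and $\cW_0=\{V\}$. For $j=1,\dots,J$, build $\cW_j$ as follows, discarding empty sets.
\begin{enumerate}
\item For each $W\in\cW_{j-1}$, put $\low(W)$ and $\high(W)$ in $\cW_j$, and list all pairs of distinct vertices $a\preceq b$ in $W\cap S_j$.
\item Remove duplicates from the union of these lists.
\item For each remaining pair $(a,b)$, compute $I=I(a,b)$ and do the following.
\begin{enumerate}
\item For each $z\in I\cap S_j$, add to $H$ the edges $uz$ for $u\in I\cap R^-(z)$ and $zu$ for $u\in I\cap R^+(z)$.
\item For each $c,d\in I\cap S_j$, possibly equal, let $U=(I\cap R^+(c))\setminus R^-(d)$ and put $\low(U)$ in $\cW_j$.
\end{enumerate}
\end{enumerate}
Output $H$.
\end{algobox}

Each $U$ is closed under descendants in $I$, so it is convex. By induction every set in every $\cW_j$ is convex. Since $S_J=V$, the family $\cW_J$ is empty.

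\subsection{Bounding the Diameter}

\begin{lemma}[Two-Pivot Lemma]\label{lem:two}
Let $\emptyset\ne X_1\subseteq\dots\subseteq X_\ell\subseteq V$. The indices $1,\dots,\ell$ can be divided into at most $(1+\log n)^2$ windows of consecutive indices such that each window $\{t_0,\dots,t_1\}$ has vertices $c\in X_{t_0}$ and $d\in X_\ell$ with
\[ X_{t_1}\cap R^+(c)\subseteq R^-(d). \]
\end{lemma}
\begin{proof}
We first prove a claim about any increasing sequence of nonempty sets $Y_t\subseteq V$ with last member $Y$.
\begin{quote}
\emph{Claim.} The indices can be divided into at most $1+\log n$ windows such that each window $\{t_0,\dots,t_1\}$ has a vertex $c\in Y_{t_0}$ for which every $z\in Y_{t_1}\cap R^+(c)$ reaches more than half of $Y\cap R^+(c)$.
\end{quote}
Let $f_t=\min_{z\in Y_t}|Y\cap R^+(z)|$. This is non-increasing in $t$ and lies in $[1,n]$. Group the indices by $\lfloor\log f_t\rfloor$, and in each window let $c$ attain $f_{t_0}$. If $z\in Y_{t_1}\cap R^+(c)$, then $Y\cap R^+(z)$ is a subset of $Y\cap R^+(c)$ of size at least $f_{t_1}>f_{t_0}/2$. This proves the claim.

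Apply the claim to the sets $X_t$. Fix a resulting window $\{r_0,\dots,r_1\}$ with vertex $c'$. Put $Y_t=X_t\cap R^+(c')$ for $r_0\le t\le r_1$, and put $Y=Y_{r_1}$. These sets contain $c'$. Every vertex of $Y$ reaches more than half of $E'=X_\ell\cap R^+(c')$.

Apply the claim again, to the sets $Y_t$. Fix a resulting window $\{t_0,\dots,t_1\}$ with vertex $c\in Y_{t_0}$, and let $E=Y\cap R^+(c)$. Every vertex of $E$ reaches more than half of $E'$. By averaging, some $d\in E'$ is reached by more than half of $E$.

Now let $z\in X_{t_1}\cap R^+(c)$. Since $c'\preceq c$, we have $z\in Y_{t_1}$, so $z$ reaches more than half of $E$. The two majorities in $E$ share a vertex $e$, and $z\preceq e\preceq d$.
\end{proof}

\begin{lemma}\label{lem:diam}
For every choice of the samples, $H$ is a $B(n,J)$-shortcut set.
\end{lemma}
\begin{proof}
Every added edge is in the transitive closure. Define the \emph{cost} of a path as the least number of vertices on a path in $G\cup H$ with the same endpoints. If a path is split, its cost is at most the sum of the costs of its parts.

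Let $g=2+(1+\log n)^2$. We show that every path $P$ inside a set $W\in\cW_{j-1}$ splits into at most $g$ subpaths, each of which has cost at most $3$ or lies inside a set of $\cW_j$. As $\cW_J$ is empty, downward induction then bounds the cost of every path by $3g^J$.

The vertices of $P$ in $\low(W)$ form a prefix, and those in $\high(W)$ form a suffix. Let $Q=\langle v_1,\dots,v_\ell\rangle$ be the rest. If $\ell\le1$ we are done. Otherwise there are $a,b\in W\cap S_j$ with $a\preceq v_1$ and $v_\ell\preceq b$, and $a\ne b$ since $G$ is acyclic. So Step~3 processes $I=I(a,b)$, which contains $Q$.

Let $S=I\cap S_j$. If some $z\in S$ satisfies $v_1\preceq z\preceq v_\ell$, then Step~3(a) gives $Q$ cost at most $3$. Suppose there is no such $z$. Apply Lemma~\ref{lem:two} to the sets $X_t=S\cap R^-(v_t)$, all of which contain $a$. Fix a window $\{t_0,\dots,t_1\}$ with vertices $c,d\in S$, and let $U$ be the corresponding set in Step~3(b). For each $t$ in the window:
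\begin{itemize}
\item $c\preceq v_t$, because $c\in X_{t_0}$.
\item $v_t\not\preceq d$, because otherwise $v_1\preceq d\preceq v_\ell$. Hence $v_t\in U$.
\item $v_t$ has no ancestor in $U\cap S_j$. Such an ancestor would lie in $X_{t_1}\cap R^+(c)\subseteq R^-(d)$, which is disjoint from $U$.
\end{itemize}
So the subpath given by the window lies in $\low(U)\in\cW_j$.
\end{proof}

\subsection{Remaining Analysis of the Shortcut Set}

Let $C$ be a large constant, $K_j=C\ln n/p_j$ and $\sigma=6Ck\ln n$. We give $V$ and the sets $\low(\cdot)$ \emph{type $-$}, and the sets $\high(\cdot)$ \emph{type $+$}.

\begin{lemma}\label{lem:narrow}
With probability at least $1-n^{-10}$, the following hold for all $j$.
\begin{enumerate}
\item[(i)] If $W\in\cW_j$ has type $\pm$, then $|R^{\pm}(v)\cap W|\le K_j$ for all $v\in W$.
\item[(ii)] If $W\in\cW_{j-1}$ has type $\pm$, then $|R^{\pm}(v)\cap W\cap S_j|\le\sigma$ for all $v\in W$.
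\end{enumerate}
\end{lemma}
\begin{proof}
We always have $|\cW_j|\le2|\cW_{j-1}|+n^4$, so $|\cW_j|\le 2^jn^4\le n^5$. Condition on $S_1,\dots,S_{j-1}$. This fixes the following $O(n^6)$ sets:
\[ R^{\pm}(v)\cap W\quad(W\in\cW_{j-1},\ v\in W),\qquad\qquad I(c,v)\setminus R^-(d)\quad(c,d,v\in V). \]
Such a set $Z$ with $|Z|>K_j$ misses $S_j$ with probability at most $n^{-C}$. If $|Z|\le K_{j-1}$, then $\E|Z\cap S_j|\le\sigma/6$, so $|Z\cap S_j|>\sigma$ has probability at most $n^{-C}$. By a union bound, assume that none of these events occurs at any level.

Statement (i) is trivial for $j=0$. For $j\ge1$, the set $R^\pm(v)\cap W$ in (i) is contained in one of the displayed sets that misses $S_j$. For sets created in Step~1 this is the definition of $\low$ and $\high$. For Step~3(b), note that the ancestors of $v$ in $U$ are exactly $I(c,v)\setminus R^-(d)$. This proves (i), and (ii) follows from (i) at level $j-1$.
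\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dag}]
Lemma~\ref{lem:diam} gives correctness. We store each set with its induced subgraph. By convexity, all the reachability information we need can be found by searches in these subgraphs.

\emph{Implementation.} Let $W$ have type $-$; type $+$ is symmetric. Two multi-source searches find $\low(W)$ and $\high(W)$. A forward search from each pivot in $W$ lists the pairs. Step~2 is a sort, and it keeps for each pair $(a,b)$ one set $W$ that listed it. To compute $I(a,b)$, search backward from $b$ in $G[W]$, and then forward from $a$ using only the edges just scanned. Steps~3(a) and~3(b) use searches in $G[I]$. Each level consists of a constant number of batches of searches, so the span is $\Ot(h)$.

\emph{Work.} The work is always at most $n^{10}$, so we may assume the conclusions of Lemma~\ref{lem:narrow}. Let $m_j$ be the total number of vertices and edges in the graphs $G[W]$ with $W\in\cW_j$. Thus $m_0\le T$. Let $N_j$ be the number of pairs of distinct vertices $a\preceq b$ in $S_j$.

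By (ii), the searches in Step~1 visit each vertex of $W$ at most $\sigma+2$ times. So Steps~1 and~2 cost $\Ot(\sigma m_{j-1})$.

Step~3 handles at most $N_j$ pairs. By (i), the backward search from $b$ visits at most $K_{j-1}$ vertices, each with at most $K_{j-1}$ incoming edges in $G[W]$. Also $I\subseteq R^-(b)\cap W$, so $|I|\le K_{j-1}$ and $|I\cap S_j|\le\sigma$. Each pair therefore costs $\Ot(\sigma^2K_{j-1}^2)$ and contributes at most $\sigma^2K_{j-1}^2$ to $m_j$. Since $\low(W)$ and $\high(W)$ are disjoint,
\[ m_j\le m_{j-1}+\sigma^2K_{j-1}^2N_j . \]
Finally,
\[ K_{j-1}^2\,\E[N_j]\le T\,(p_jK_{j-1})^2=T\,(Ck\ln n)^2 . \]
Summing over the $J\le\log n$ levels, the expected work is $\Ot(\sigma^3k^2T)=\Ot(Tk^5)$.
\end{proof}

\section{Parallel Reachability}\label{sec:reach}

We now remove the assumptions of acyclicity and small height. The same argument handles weights. We begin with short paths.

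\begin{lemma}\label{lem:short}
Let $F$ be a digraph with $n$ vertices, $m$ edges and positive integer weights. Let $1\le r<n$ and $1\le J\le\log n$ be integers, and put $B=B(n^2,J)$. Let $\tau$ be the number of pairs $(u,v)$ with $\dist_F(u,v)\le r$. With $\Ot(m+\tau r^7n^{5/J})$ expected work and $\Ot(r)$ span, we can compute a set $H$ of at most $\tau$ valid edges such that $\dist^{(B)}_{F\cup H}(u,v)=\dist_F(u,v)$ for all these pairs.
\end{lemma}
\begin{proof}
Form a DAG on $V\times\{0,\dots,r\}$ with an edge from $(u,t)$ to $(v,t+w(uv))$ for each edge $uv$ and each $t$ with $t+w(uv)\le r$. It has $n(r+1)\le n^2$ vertices, and its paths have at most $r$ hops. If $(u,t)$ reaches $(v,t')$, then $\dist_F(u,v)\le t'-t$. So its transitive closure has size at most $\tau(r+1)^2$.

Apply Theorem~\ref{thm:dag}. Turn each shortcut from $(u,t)$ to $(v,t')$ into a valid edge $uv$ of weight $t'-t$. A $u$--$v$ path of length $\ell\le r$ lifts to a path from $(u,0)$ to $(v,\ell)$. The shortcut version of the lift projects to a walk of length at most $\ell$ with at most $B$ hops.
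\end{proof}

Fix $\eps$ as in Theorem~\ref{thm:hop}, and set
\[ \delta=\frac1{4\lceil\log n\rceil\lceil1/\eps\rceil},\qquad \gamma=\frac3\delta=\Ot(1). \]
Let $h$ be even. An \emph{$h$-halving set} for a digraph $F$ with positive integer weights is a set $H$ of valid edges such that
\[ \dist^{(h/2)}_{F\cup H}(u,v)\le\dist_F(u,v)+h\qquad\text{whenever }\dist_F(u,v)\le\gamma h. \]

\begin{lemma}\label{lem:halve}
An $(h,\eps)$-hopset of $G$ can be obtained from $O(\log^2n)$ computations of $h$-halving sets. Each is performed on a reweighting of $G$ together with the edges output so far. The overhead is near-linear work and polylogarithmic span per computation.
\end{lemma}
\begin{proof}
We perform $\lceil\log n\rceil$ rounds. Let $G'$ be the current graph, with integer weights $w$, and let $w_{\max}$ be the larger of $1$ and the largest weight in $G$. For each power of two $\Delta\in[1,4nw_{\max}]$, put $\theta=\delta\Delta/(2h)$. Let $F$ be $G'$ with weights $\lfloor w(e)/\theta\rfloor+1$, and compute an $h$-halving set of $F$. An output edge of weight $y$ is added to $G'$, at the end of the round, with weight $\lfloor\theta y\rfloor$. It is valid because $\theta\,\dist_F\ge\dist_G$ and distances in $G$ are integers.

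Let $Q$ be a path of $G'$ with at most $h$ hops and length at most $2nw_{\max}$. Take the least $\Delta\ge w(Q)$. In $F$, the length of $Q$ is at most $w(Q)/\theta+h\le\gamma h$. So after the round, its endpoints are joined by a path with at most $h/2$ hops and length at most
\[ w(Q)+2h\theta=w(Q)+\delta\Delta. \]
This new length is at most $(1+2\delta)w(Q)$. Indeed, $\Delta\le2w(Q)$ if $w(Q)\ge1$, and if $w(Q)=0$ the new length is an integer smaller than $1$.

Start from a shortest path in $G$, and in each round apply this to consecutive blocks of $h$ hops, the last possibly shorter. A path with $\ell$ hops becomes one with at most $(\ell+h)/2$ hops. After all rounds it has at most $h$ hops, and its length has grown by a factor of at most $(1+2\delta)^{\lceil\log n\rceil}\le e^{\eps/2}\le1+\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hop}(a)]
Take $h=2\lceil B(n^2,J)\rceil$ and $r=\gamma h$. Both are $(\log n)^{O(J)}$, and $r<n$. Lemma~\ref{lem:short} computes an $h$-halving set. Valid edges do not change reachability, so $\tau\le T$ and there are at most $T$ edges in every call. Now apply Lemma~\ref{lem:halve}.
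\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nc} for reachability]
We may assume $\mu\le1$. Give all edges weight $1$, apply Theorem~\ref{thm:hop}(a) with $\eps=1$ and $J=\lceil6/\mu\rceil$, and run a BFS in $G\cup H$.
\end{proof}

\section{Hopset Construction}\label{sec:hopset}

To prove Theorem~\ref{thm:hop}(b), it suffices by Lemma~\ref{lem:halve} to prove the following.

\begin{lemma}\label{lem:local}
For each $x\in[1,n]$ there is an even $h\le\sqrt{n/x}\cdot n^{o(1)}$ with the following property. Given a digraph $F$ with $n$ vertices, $m$ edges and positive integer weights, we can compute with high probability an $h$-halving set of expected size $\Ot(nx)$, using $\Ot(m+nx)$ expected work and $\Ot(h)$ span.
\end{lemma}

We decompose $F$ until few pairs are close to each other, and then apply Lemma~\ref{lem:short}.

\subsection{The Decomposition}

Set
\[ J=\lfloor\sqrt{\log n}\rfloor,\qquad B=\lceil B(n^2,J)\rceil,\qquad \kappa=100\gamma\lceil\log n\rceil,\qquad \lambda=\kappa^2/16, \]
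\[ r=50(B+6)\gamma\kappa,\qquad \xi=r^7n^{5/J}. \]
Then $\kappa$ and $\lambda$ are polylogarithmic, while $B$, $r$ and $\xi$ are $n^{o(1)}$. In this section the sampling rates are $p_j=\min\{1,\lambda^j/n\}$. The number of levels $D$ is the least positive integer for which $\lambda^D\ge\xi n/x$ or $p_{D-1}=1$. Put
\[ h=50(B+6)\kappa^{D+7},\qquad L=\gamma h,\qquad \ell_j=L/\kappa^{j+6},\qquad \rho_j=\kappa^4\ell_j\qquad(-6\le j\le D). \]
Thus $\ell_D=r$. By minimality, $\lambda^D\le\lambda\xi n/x$ and $D=O(\log n/\log\log n)$; in particular $D\le\log n$. Hence $\kappa^D=4^D\lambda^{D/2}\le\sqrt{n/x}\cdot n^{o(1)}$, which gives the required bound on $h$.

We build successively finer partitions $\Pi_j$ of $V$ into \emph{cells}, with $\Pi_j=\{V\}$ for $j\le0$. Let $d_j(u,v)$ be the distance from $u$ to $v$ in the subgraph induced by their cell of $\Pi_j$, or $\infty$ if they are in different cells. Thus $d_j\le d_{j+1}$. For a path $Q$, the quantities $d_j(z,Q)$ and $d_j(Q,z)$ are minima over the vertices of $Q$.

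\begin{algobox}{Decompose and Shortcut}
For $j=0,\dots,D-1$:
\begin{enumerate}
\item Sample each vertex into $S_j$ independently with probability $p_j$. Independently, choose one radius $\rho$ uniformly from $[\rho_j,2\rho_j]$.
\item For each $z\in S_j$, add every edge $vz$ and $zv$ whose $d_{j-6}$-distance is at most $\rho_{j-6}$, with that distance as its weight.
\item Label each vertex $v$ with the two sets
\[ A^-(v)=\{z\in S_j:d_j(z,v)\le\rho\},\qquad A^+(v)=\{z\in S_j:d_j(v,z)\le\rho\}. \]
\item Obtain $\Pi_{j+1}$ by splitting each cell according to labels, except that each $v$ with $A^-(v)\cap A^+(v)\ne\emptyset$ becomes a singleton.
\end{enumerate}
Finally, if $p_{D-1}<1$, apply Lemma~\ref{lem:short} with parameters $r,J$ to the disjoint union of the subgraphs induced by the cells of $\Pi_D$.
\end{algobox}

The added edges are valid. They are only output, and are not used in defining the $d_j$. If $p_{D-1}=1$, all cells of $\Pi_D$ are singletons and the final step is not needed.

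A path $Q$ inside a cell of $\Pi_j$ is \emph{bridged} at level $j$ if some $z\in S_j$ has $d_j(z,Q)\le\rho$ and $d_j(Q,z)\le\rho$. A vertex $a$ \emph{survives} for $Q$ if $Q$ is not bridged and some $u\in Q$ has the same label as $a$ and satisfies $d_j(a,u)\le2\rho_{j+1}$.

\begin{lemma}\label{lem:tour}
Fix $\Pi_j$, $\rho$, and a path $Q$ of length at most $\ell_j$ inside a cell. Over the choice of $S_j$, the expected number of survivors for $Q$ is at most $2/p_j$. The same holds with $d_j(u,a)$ in place of $d_j(a,u)$ in the definition.
\end{lemma}
\begin{proof}
Let $Z=\{a:d_j(a,Q)\le2\rho_{j+1}\}$. For $a\in Z$, let $t(a)$ be the first vertex $u$ of $Q$ with $d_j(a,u)\le2\rho_{j+1}$. Order $Z$ by the position of $t(a)$, breaking ties arbitrarily. For $a$ before $b$, say that $b$ \emph{beats} $a$ if $d_j(a,b)\le\rho$, and otherwise that $a$ beats $b$. This defines a tournament that does not depend on $S_j$.

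Suppose $Q$ is not bridged. Then no pivot in $Z$ belongs to $A^+(u)$ for any $u\in Q$. In particular a pivot does not survive. Nor does a vertex beaten by a pivot. To see this, let $a$ come before $b$.
\begin{itemize}
\item If $b\in S_j$ beats $a$, then $b\in A^+(a)$. So $a$ shares its label with no vertex of $Q$.
\item If $a\in S_j$ beats $b$, then $a\notin A^-(b)$. Any $u\in Q$ with $d_j(b,u)\le2\rho_{j+1}$ is at or after $t(a)$. So $d_j(a,u)\le2\rho_{j+1}+\ell_j\le\rho$, and $a\in A^-(u)$.
\end{itemize}
A vertex beaten by $i$ others therefore survives with probability at most $(1-p_j)^{i+1}$. In a tournament, at most $2i+1$ vertices are beaten by at most $i$ others. Sorting the vertices by this number bounds the expectation by $2\sum_{i\ge1}(1-p_j)^i\le2/p_j$. The second statement follows by reversing all edges.
\end{proof}

Apply the lemma to a one-vertex path $v$. If it is bridged, it becomes a singleton. Otherwise every $u$ with $d_{j+1}(u,v)\le2\rho_{j+1}$ survives. Hence
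\begin{equation}\label{eq:ball}
\E\,\bigl|\{u:d_{j+1}(u,v)\le2\rho_{j+1}\}\bigr|\le3/p_j ,
\end{equation}
and likewise in the other direction.

\subsection{The Subproblem Tree}

Fix a path $P$ of length at most $L$. The \emph{position} of a vertex of $P$ is the length of the prefix ending there. Split $P$ into level-$j$ \emph{segments} according to $\lfloor\text{position}/\ell_j\rfloor$. Segments of different levels are nested. Each level-$j$ segment has length less than $\ell_j$, and there are at most $g_j=2\kappa^{j+6}$ of them.

We define a forest of \emph{pieces}. A level-$j$ piece is a subpath of $P$ lying in one level-$j$ segment and one cell of $\Pi_j$. For $-6\le j\le0$ the pieces are the segments, with parents given by containment. For $0\le j<D$, a level-$j$ piece $Q$ is treated as follows.
\begin{itemize}
\item If $Q$ is bridged, it is a leaf.
\item Otherwise, if some edge $uv$ of $Q$ has $A^-(u)\not\subseteq A^-(v)$ or $A^+(v)\not\subseteq A^+(u)$, then $Q$ is \emph{spoiled} and is a leaf.
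\item Otherwise, intersect $Q$ with the level-$(j+1)$ segments to get its \emph{parts}. Split each part wherever the label changes. The resulting subpaths are the children of $Q$.
\end{itemize}
In the last case $A^-$ only grows along $Q$ and $A^+$ only shrinks. So the children within one part have distinct labels and lie in distinct cells of $\Pi_{j+1}$.

Let $q_j$ be the number of level-$j$ pieces. For a level-$j$ piece $Q$, put
\[ N(Q)=|\{z:d_j(z,Q)\le2\rho_j\}|+|\{z:d_j(Q,z)\le2\rho_j\}|, \]
and let $M_j$ be the sum of $N(Q)$ over all level-$j$ pieces.

\begin{lemma}\label{lem:count}
We have $\E[q_j]\le\kappa^{j+7}$ for $-6\le j\le D$, and $p_j\E[M_j]\le\frac34\kappa^{j+8}$ for $0\le j\le D$. The expected total length of the spoiled pieces is at most $h/100$.
\end{lemma}
\begin{proof}
Condition on everything before level $j$. Intersecting all level-$j$ pieces with the level-$(j+1)$ segments gives at most $q_j+g_{j+1}$ parts, and these are now fixed.

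Along a piece that is neither bridged nor spoiled, each label change is caused by a pivot entering $A^-$ or leaving $A^+$. Each pivot does each at most once, and it is then counted in the corresponding term of $N(Q)$. Therefore
\[ \E[q_{j+1}]\le\E[q_j]+g_{j+1}+p_j\E[M_j]. \]

Next consider a part $Q'$ of such a piece. It is not bridged, and its children lie in distinct cells. So the sets $\{z:d_{j+1}(z,Q'')\le2\rho_{j+1}\}$, over its children $Q''$, are disjoint and consist of survivors for $Q'$. The same holds in the other direction. Lemma~\ref{lem:tour} gives $\E[M_{j+1}]\le(4/p_j)(\E[q_j]+g_{j+1})$, and hence
\[ p_{j+1}\E[M_{j+1}]\le4\lambda\,(\E[q_j]+g_{j+1}). \]

For $j\le0$ we have $q_j\le g_j\le\kappa^{j+7}$, and also $p_0M_0\le2g_0\le\frac34\kappa^8$. Assume both claimed bounds at level $j$. Then $\E[q_j]+g_{j+1}\le3\kappa^{j+7}$. The two recurrences give
\[ \E[q_{j+1}]\le3\kappa^{j+7}+\tfrac34\kappa^{j+8}\le\kappa^{j+8},\qquad p_{j+1}\E[M_{j+1}]\le\tfrac34\kappa^{j+9}. \]

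It remains to bound the spoiled pieces. For an edge $uv$ of $Q$ and a fixed vertex $z$, we have $d_j(z,v)\le d_j(z,u)+w(uv)$. So the event $d_j(z,u)\le\rho<d_j(z,v)$ has probability at most $w(uv)/\rho_j$, and it is possible only if $d_j(z,Q)\le2\rho_j$. The other direction is symmetric. Summing over edges and vertices, $Q$ is spoiled with probability at most $p_jN(Q)\,\ell_j/\rho_j$. The expected spoiled length at level $j$ is thus at most
\[ \ell_j\,\kappa^{-4}\,p_j\E[M_j]\le L/\kappa^2. \]
Over all levels this is at most $D\gamma h/\kappa^2\le h/100$.
\end{proof}

\subsection{Analysis of the Hopset}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
\emph{Rerouting.} Suppose a level-$j$ piece $Q$ is bridged by $z$. \emph{Mark} its level-$(j-6)$ ancestor $Q^*$, which runs from $u$ to $v$, say. There are $y,y'\in Q$ with $d_j(y,z)\le2\rho_j$ and $d_j(z,y')\le2\rho_j$. Following $Q^*$ up to $y$, and from $y'$ onward, gives
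\[ d_{j-6}(u,z)+d_{j-6}(z,v)\le w(Q^*)+w(Q)+4\rho_j\le w(Q^*)+5\rho_j . \]
Each of the two distances is at most $\ell_{j-6}+2\rho_j\le\rho_{j-6}$. So Step~2 adds edges that replace $Q^*$ by at most two hops, with additive error at most $5\rho_j$.

The path $P$ splits into the maximal marked pieces, together with the spoiled pieces and level-$D$ pieces that are not contained in a marked piece. We reroute the marked pieces as above. We leave each spoiled piece unchanged; its number of hops is at most its length. Each level-$D$ piece has length less than $r$, so the final step replaces it by at most $B$ hops with no error.

\emph{Hops.} Counting also the edges between pieces, Lemma~\ref{lem:count} bounds the expected number of hops by
\[ 3\sum_{j=-6}^{D}\E[q_j]+B\,\E[q_D]+\frac h{100}\le(6+B)\kappa^{D+7}+\frac h{100}\le\frac h{20}. \]

\emph{Error.} Since $\rho_j=L/\kappa^{j+2}$, the expected additive error is at most
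\[ \sum_{j=0}^{D-1}5\rho_j\,\E[q_{j-6}]\le\frac{5D\gamma h}{\kappa}\le\frac h{20}. \]
By Markov's inequality, with probability at least $1/2$ the new path has at most $h/2$ hops and error at most $h$. Fix one shortest path for each pair at distance at most $L$. The union of $O(\log n)$ independent runs handles all of them with high probability, and is then an $h$-halving set.

\emph{Work and size.} The sample $S_j$ is independent of $\Pi_j$ and $\Pi_{j-6}$. By \eqref{eq:ball}, each vertex is visited in expectation by $O(\lambda^7)$ of the searches in Steps~2 and~3 of level $j$. (For $j\le6$, use $\E|S_j|\le\lambda^6$ instead.) These steps therefore take $\Ot(m)$ expected work and add $\Ot(n)$ edges in expectation. Step~4 sorts the labels.

If the final step is run, then $\lambda^D\ge\xi n/x$. Since $r\le2\rho_D$, inequality \eqref{eq:ball} gives
\[ \E[\tau]\le\frac{3n}{p_{D-1}}=\frac{3\lambda n^2}{\lambda^D}\le\frac{3\lambda nx}{\xi}. \]
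By Lemma~\ref{lem:short}, that step takes $\Ot(m+\xi\,\E[\tau])=\Ot(m+nx)$ expected work and adds $\Ot(nx)$ edges in expectation.

\emph{Span.} Every search has radius at most $\rho_{-6}=\kappa^4\gamma h=\Ot(h)$. There are at most $\log n$ levels, and the final step has span $\Ot(r)\le\Ot(h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hop}(b)]
Combine Lemmas~\ref{lem:halve} and~\ref{lem:local}. Each of the $O(\log^2n)$ calls adds $\Ot(nx)$ edges in expectation, regardless of how many edges its input has. So every call is made on a graph with $\Ot(m+nx)$ edges in expectation.
\end{proof}

\section{Parallel SSSP}\label{sec:sssp}

We use the same reduction from exact to approximate distances as \cite{ABPS26,HLMT26}.

\begin{proposition}[Theorem 1.7 and Lemma 3.1 of \cite{RHMGZ23}]\label{prop:exact}
Exact single-source distances in a digraph with polynomially bounded non-negative integer weights can be computed with $\mathrm{polylog}(n)$ calls to a $(1+O(1/\log n))$-approximate single-source distance algorithm, plus $\Ot(m)$ work and $\mathrm{polylog}(n)$ span. The calls are on digraphs with $O(n)$ vertices, $\Ot(m)$ edges and polynomially bounded weights.
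\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:nc}]
Let $H$ be an $(h,\eps)$-hopset, with $\eps$ a small multiple of $1/\log n$. For each scale $\Delta$, round the weights of $G\cup H$ as in Lemma~\ref{lem:halve}, and search from $s$ up to distance $\gamma h$. For each vertex, return the least value of $\lfloor\theta\cdot\text{distance}\rfloor$ over all scales. The calculation in that lemma shows that this is a $(1+2\delta)(1+\eps)$-approximation. It takes $\Ot(m+|H|)$ work and $\Ot(h)$ span. Proposition~\ref{prop:exact} then gives exact distances, and in particular reachability.

Using Theorem~\ref{thm:hop}(b) for $H$ proves the general bound in Theorem~\ref{thm:main}, and $x=m/n$ gives the first bound. Using Theorem~\ref{thm:hop}(a) with $J=\lceil6/\mu\rceil$ and $T\le n^2$ proves the SSSP part of Theorem~\ref{thm:nc}.

To obtain a shortest path tree as well, first replace each weight $w$ by $nw+1$. Shortest paths for the new weights are shortest for the old ones, and the old distances are recovered by dividing by $n$ and rounding down. The new weights are positive, so each reachable vertex other than $s$ may take any tight incoming edge as its parent edge.
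\end{proof}

\section{Open Problems}\label{sec:open}

\paragraph{The Sparse Regime.}
For $m=O(n)$ our span is still $n^{1/2+o(1)}$. Our intervals overlap heavily, so the method of Section~\ref{sec:shortcut} does not benefit from having few edges. Shortcut sets with $\Ot(m)$ edges and $(n^2/m)^{1/3}$ hops exist \cite{KP22}. Can the span $n/\sqrt m$ be beaten by a polynomial factor with near-linear work?

\paragraph{Near-linear Work and Polylogarithmic Span Together.}
On dense graphs we achieve either $\Ot(n^2)$ work and $n^{o(1)}$ span, or $O(n^{2+\mu})$ work and polylogarithmic span. We do not know how to get $\Ot(n^2)$ work, or even $n^{2+o(1)}$ work, with polylogarithmic span. In our construction the obstacle is that the numbers of windows from Lemma~\ref{lem:two} multiply across levels.

\begin{thebibliography}{RHMGZ23}

\bibitem[ABPS26]{ABPS26} V.~Ashvinkumar, A.~Bernstein, M.~Probst Gutenberg and T.~Saranurak. Parallel reachability and shortest paths on non-sparse digraphs: near-linear work and sub-square-root depth. arXiv:2605.03892, 2026.

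\bibitem[BW23]{BW23} A.~Bernstein and N.~Wein. Closing the gap between directed hopsets and shortcut sets. SODA 2023.

\bibitem[CF23]{CF23} N.~Cao and J.~T.~Fineman. Parallel exact shortest paths in almost linear work and square root depth. SODA 2023.

\bibitem[CFR20]{CFR20} N.~Cao, J.~T.~Fineman and K.~Russell. Efficient construction of directed hopsets and parallel approximate shortest paths. STOC 2020.

\bibitem[Fin18]{Fin18} J.~T.~Fineman. Nearly work-efficient parallel algorithm for digraph reachability. STOC 2018.

\bibitem[Hes03]{Hes03} W.~Hesse. Directed graphs requiring large numbers of shortcuts. SODA 2003.

\bibitem[HJS26]{HJS26} B.~Haeupler, Y.~Jiang and T.~Saranurak. Reducing shortcut and hopset constructions to shallow graphs. 2026.

\bibitem[HLMT26]{HLMT26} G.~Hoppenworth, G.~Z.~Li, S.~Mahabadi and J.~Tarnawski. Semi-streaming reachability and shortest paths in $n^{1/3+o(1)}$ passes. arXiv:2611.05061, 2026.

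\bibitem[JLS19]{JLS19} A.~Jambulapati, Y.~P.~Liu and A.~Sidford. Parallel reachability in almost linear work and square root depth. FOCS 2019.

\bibitem[KK90]{KK90} M.-Y.~Kao and P.~N.~Klein. Towards overcoming the transitive-closure bottleneck: efficient parallel algorithms for planar digraphs. STOC 1990.

\bibitem[KP22]{KP22} S.~Kogan and M.~Parter. New diameter-reducing shortcuts and directed hopsets: breaking the $O(\sqrt n)$ barrier. SODA 2022.

\bibitem[KP26]{KP26} S.~Kogan and M.~Parter. $\widetilde O(1)$-depth parallel reachability faster than transitive closure. arXiv:2608.13231, 2026.

\bibitem[KS97]{KS97} P.~N.~Klein and S.~Subramanian. A randomized parallel algorithm for single-source shortest paths. J.~Algorithms 25(2), 1997.

\bibitem[OAI26]{OAI26} OpenAI. An upper bound of $9/4$ for the matrix multiplication exponent. Preprint, github.com/openai/math, 2026.

\bibitem[RHMGZ23]{RHMGZ23} V.~Rozho\v{n}, B.~Haeupler, A.~Martinsson, C.~Grunau and G.~Zuzic. Parallel breadth-first search and exact shortest paths and stronger notions for approximate distances. STOC 2023. arXiv:2210.16351.

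\bibitem[UY91]{UY91} J.~D.~Ullman and M.~Yannakakis. High-probability parallel transitive-closure algorithms. SIAM J.~Comput. 20(1), 1991.

\end{thebibliography}
\end{document}
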